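\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Sobolev Extension Operators in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $m\ge1$ and $1<p<\infty$. We prove that every set $E\subseteq\R^n$ admits a linear extension operator $W^{m,p}(E)\to W^{m,p}(\R^n)$ whose norm is bounded independently of $E$ and of the dimension $n$. For the homogeneous space $L^{m,p}(\R^n)$, linear extension operators also exist for every $E$, and the best bound for their norms is of exact order $n^{(m-1)|1/2-1/p|}$.
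\end{abstract}
\maketitle

\section{Introduction}

Let $m,n\ge1$ and $1<p<\infty$, and let $q=p/(p-1)$. We write $|\nabla^lF|$ for the Euclidean length of the array $(\partial_{i_1}\cdots\partial_{i_l}F)$. The letter $\X$ stands for one of two spaces of real-valued functions:
\begin{itemize}
\item $\X=W^{m,p}(\R^n)$, with the norm $\|F\|_\X=\bigl(\sum_{l=0}^m\|\nabla^lF\|_p^p\bigr)^{1/p}$;
\item $\X=L^{m,p}(\R^n)$, with the seminorm $\|F\|_\X=\|\nabla^mF\|_p$.
\end{itemize}
We define $F(x)$ as the limit of the averages of $F$ over small balls about $x$. This limit exists outside a set of $(m,p)$-capacity zero \cite{AH}, and we identify functions that agree outside such a set. (If $mp>n$, only the empty set has capacity zero.) Thus every $E\subseteq\R^n$ has a trace space $\X(E)=\{F|_E:F\in\X\}$, with
$$\|f\|_{\X(E)}=\inf\{\|F\|_\X:F|_E=f\}.$$
A linear map $T:\X(E)\to\X$ is an \underline{extension operator} with norm $A\ge1$ if $(Tf)|_E=f$ and $\|Tf\|_\X\le A\|f\|_{\X(E)}$ for all $f$.

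For $p>n$, Fefferman, Israel and Luli \cite{FIL1} constructed extension operators for arbitrary $E$, with norms depending on $m,n,p$. In \cite{FIL2} they showed that such operators cannot in general be chosen to have bounded depth. The range $n/m<p\le n$ is proposed as a problem in \cite{FIL1}. Yang, Yuan and Zhao \cite{YYZ} have recently settled the case $m=n=2$.

This leaves two questions. Does $\X(E)$ always have an extension operator? If so, how must its norm grow with the dimension? We answer both.

\begin{thm}\label{thmW}
For every $n$ and every $E\subseteq\R^n$, the space $W^{m,p}(E)$ has an extension operator whose norm depends only on $m$ and $p$.
\end{thm}

\begin{thm}\label{thmL}
Let $A(m,n,p)$ be the infimum of all $A$ such that $L^{m,p}(E)$ has an extension operator with norm $A$ for every $E\subseteq\R^n$. Then
$$c\,n^{(m-1)|\frac12-\frac1p|}\le A(m,n,p)\le C\,n^{(m-1)|\frac12-\frac1p|},$$
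where $c,C>0$ depend only on $m$ and $p$.
\end{thm}

Both upper bounds come from a more general statement. A \underline{module} is a closed subspace $M\subseteq W^{m,p}(\R^n)$ such that $\varphi M\subseteq M$ for all $\varphi\in C_c^\infty(\R^n)$.

\begin{thm}\label{thmM}
Every module in $W^{m,p}(\R^n)$ is the range of a linear projection whose norm is bounded in terms of $m$ and $p$ alone.
\end{thm}

To obtain Theorem \ref{thmW}, let $\Pi$ project onto the module $\{F:F|_E=0\}$ and set $T(F|_E)=F-\Pi F$. Other choices of $M$ give the same conclusion for traces of jets, and for traces defined almost everywhere on a measurable set.

The dimension disappears because the whole problem can be read off from affine slices of a fixed dimension. In Section 2 we define a measure $d\tau$ on affine maps $\tau:\R^k\to\R^n$ whose linear part is Gaussian. For trace norms, the reduction takes the following form. (A function with no extension has infinite norm.)

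\begin{thm}\label{thmS}
Let $k$ be the least integer greater than $m\max(p,q)$, and let $n>k$. If $E\subseteq\R^n$ is closed and $f:E\to\R$ is continuous, then
$$c\,\|f\|^p_{W^{m,p}(E)}\le\int\|f\circ\tau\|^p_{W^{m,p}(\tau^{-1}E)}\,d\tau\le C\,\|f\|^p_{W^{m,p}(E)},$$
where $c,C>0$ depend only on $m$ and $p$.
\end{thm}

Theorems \ref{thmM} and \ref{thmS} are proved in Section 2, and Theorem \ref{thmL} in Section 3. Theorem \ref{thmM} relies on its own fixed-dimension case, which is proved in Section 4.

We comment on some earlier work. The case $p>n$ goes back to Shvartsman \cite{Sh} for $m=1$ and to Israel \cite{Is} for $m=n=2$. For $m=1$ and $p\le n$, Tyulenev \cite{Ty} gave an almost sharp description of traces on compact sets. Dependence on the dimension has been studied for $C^m$ jets by Chang \cite{Ch}, and for $C^{m-1,1}$ by Carruth, Frei-Pearson and Israel \cite{CFI}.

Weighted trees were linked to the range $p<n$ in \cite{FK,CI}. The scalar extension problem on trees was solved in \cite{YYZ} and by Jiang and Luli \cite{JL}. Both papers use an energy minimizer to measure distance along the tree, and so does our Lemma \ref{tree}, which is a vector-valued version of their theorem. A tree of B-splines like that of Section 4 appears in \cite{YYZ}, and the proof of Lemma \ref{square} is modeled on Wolff's inequality (see \cite{AH}). Our slicing argument is inspired by the method of rotations and by the energy proofs of the Marstrand--Mattila theorems. The example in Section 3.2 is a tensor power of one of the type found by Sobczyk \cite{So}.

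\section{Proofs of Theorems \ref{thmM} and \ref{thmS}}

In Sections 2 and 3, the constants $c,C$ depend only on $m$ and $p$. Let $k$ be as in Theorem \ref{thmS}, and write $W_n=W^{m,p}(\R^n)$.

Suppose that $n>k$. Let $\Gamma$ be the open set of $n\times k$ matrices $\omega$ whose top $k\times k$ block $\omega_0$ is invertible. Let $d\omega$ be the standard Gaussian probability measure on $\Gamma$. We identify $\tau=(\omega,y)\in\Omega:=\Gamma\times\R^{n-k}$ with the affine map $\tau(z)=\omega z+(0,y)$, and set $d\tau=|\det\omega_0|\,d\omega\,dy$. Then $(\tau,z)\mapsto(\tau(z),\omega)$ is a measure-preserving diffeomorphism of $\Omega\times\R^k$ onto $\R^n\times\Gamma$.

Let $\W=L^p(\Omega;W_k)$. We regard $G=(G^\tau)\in\W$ as a function on $\R^n\times\Gamma$, by $G^\tau(z)=G(\tau(z),\omega)$. Note that $C_c^\infty(\R^n\times\Gamma)$ is dense in $\W$. Define
$$(\cS F)(x,\omega)=F(x),\qquad(\cA G)(x)=\int_\Gamma G(x,\omega)\,d\omega.$$
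Thus $(\cS F)^\tau=F\circ\tau$ and $\cA\cS=I$.

\begin{lem}\label{fixed}
Theorem \ref{thmM} holds with a bound that depends on $m,n,p$.
\end{lem}

\begin{lem}\label{slice}
The operators $\cS:W_n\to\W$ and $\cA:\W\to W_n$ have norms at most $C$.
\end{lem}

The point of Lemma \ref{slice} is that $G(\cdot,\omega)$ is smooth in only $k$ directions, yet its average is smooth in all $n$.

We first deduce Theorem \ref{thmM} from these lemmas. By Lemma \ref{fixed} we may assume that $n>k$. Let $(F_i)$ be a dense sequence in $M$, and let $(\varphi_j)$ be a sequence in $C_c^\infty(\R^k)$ that is dense for the $C^m$ norm. Let $G_1,G_2,\dots\in\W$ be the rational linear combinations of the functions $\varphi_j(z)F_i(\tau(z))$; we use Borel representatives of the maps $\tau\mapsto(\cS F_i)^\tau$. The closure $M^\tau$ of $\{G_l^\tau:l\ge1\}$ is a module in $W_k$ that contains each $(\cS F_i)^\tau$. We claim that
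\begin{equation}\label{back}
G\in\W,\quad G^\tau\in M^\tau\text{ for a.e. }\tau\quad\Longrightarrow\quad\cA G\in M.
\end{equation}
Indeed, such a $G$ is a limit of finite sums $\sum_l1_{B_l}(\tau)G_l$. Approximating $1_{B_l}$ boundedly and a.e.\ by test functions, we see that $G$ is a limit of finite sums of terms $\psi\cdot\cS F_i$, with $\psi\in C_c^\infty(\R^n\times\Gamma)$. Since $\cA(\psi\cdot\cS F_i)=(\cA\psi)F_i\in M$, Lemma \ref{slice} gives \eqref{back}.

By Lemma \ref{fixed}, there is a projection $\Pi^\tau$ onto $M^\tau$ of norm at most $C$. We may choose it measurably. To see this, note that the operators on $W_k$ of norm at most $C$ form a compact metrizable space in the weak operator topology. Such an operator $\Pi$ projects onto $M^\tau$ exactly when $\Pi G_l^\tau=G_l^\tau$ for all $l$, and $\inf_l\|\Pi H-G_l^\tau\|=0$ for all $H$ in a countable dense set. These conditions are Borel in $(\tau,\Pi)$, so the Jankov--von Neumann selection theorem \cite[18.1]{Ke} applies.

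Set $(\widetilde\Pi G)^\tau=\Pi^\tau G^\tau$. The operator $\cA\widetilde\Pi\cS$ has norm at most $C$, takes values in $M$ by \eqref{back}, and fixes every $F_i$. This proves Theorem \ref{thmM}.

\subsection{Proof of Lemma \ref{slice}}
We use two theorems of Stein, in which the constants do not depend on the dimension. For $1<r<\infty$ and $t\in\R$,
\begin{equation}\label{imag}
\|(-\Delta)^{it}\|_{L^r\to L^r}\le C_re^{C_r|t|};
\end{equation}
see \cite[Chapter IV]{St1}. For $l\le m$ and $F\in C_c^\infty$,
\begin{equation}\label{riesz}
c\|(-\Delta)^{l/2}F\|_p\le\|\nabla^lF\|_p\le C\|(-\Delta)^{l/2}F\|_p.
\end{equation}
The case $l=1$ is in \cite{St2}. It extends to functions with values in a Hilbert space by Gaussian randomization, and iteration then gives \eqref{riesz}.

For complex $a$, let $(\Theta_aF)(\cdot,\omega)$ be obtained from $F$ by the Fourier multiplier $(|\omega^{T}\xi|/|\xi|)^a$. For fixed $\xi\neq0$, the vector $g=\omega^T\xi/|\xi|$ is a standard Gaussian in $\R^k$. By Plancherel's theorem,
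$$\|\Theta_aF\|^2_{L^2(\R^n\times\Gamma)}=\E|g|^{2\operatorname{Re}a}\,\|F\|_2^2.$$
The expectation is independent of $n$, and it is finite when $|\operatorname{Re}a|<k/2$. If $\operatorname{Re}a=0$, then $\Theta_a=(-\Delta_z)^{a/2}\cS(-\Delta_x)^{-a/2}$. In that case \eqref{imag} bounds $\Theta_a$ on every $L^r$, $1<r<\infty$.

Choose $\vartheta$ with $2m/k<\vartheta<2/\max(p,q)$. For $s\in\{p,q\}$ there is $r\in(1,\infty)$ with $1/s=(1-\vartheta)/r+\vartheta/2$. Apply Stein's interpolation theorem between the lines $\operatorname{Re}a=0$ and $\operatorname{Re}a=\pm l/\vartheta$. We find that
$$\|\Theta_{\pm l}\|_{L^s(\R^n)\to L^s(\R^n\times\Gamma)}\le C\qquad(1\le l\le m).$$
For test functions $F$ and $G$, taking Fourier transforms in $x$ shows that
$$(-\Delta_z)^{l/2}\cS F=\Theta_l(-\Delta_x)^{l/2}F,\qquad(-\Delta_x)^{l/2}\cA G=\Theta_{-l}^*(-\Delta_z)^{l/2}G.$$
By \eqref{riesz} in $\R^n$ and in $\R^k$, it follows that $\|\nabla_z^l\cS F\|_p\le C\|\nabla^lF\|_p$ and $\|\nabla^l\cA G\|_p\le C\|\nabla_z^lG\|_p$. Both inequalities are trivial for $l=0$. The lemma follows by density. \hfill$\qed$

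\subsection{Proof of Theorem \ref{thmS}}
We use three standard facts \cite[Chapters 2 and 6]{AH}.
\begin{itemize}
\item A set $Z$ has capacity zero if and only if there are functions of arbitrarily small norm that are $\ge1$ a.e.\ in a neighborhood of $Z$.
\item If $\sum_j\|F_j-F\|<\infty$, then $F_j\to F$ outside a set of capacity zero.
\item For closed $E$ and continuous $f$, we have $F|_E=f$ if and only if $\langle\mu,F\rangle=\int f\,d\mu$ for each positive measure $\mu\in W_n^*$ with compact support in $E$.
\end{itemize}
The positive measures on a closed ball with bounded $W_k^*$ norm form a weakly compact set. Hence, by the third fact, the set of pairs $(\tau,H)$ such that $H\in W_k$ fails to extend $f\circ\tau$ is a countable union of closed sets. So the integrand in Theorem \ref{thmS} is measurable, and nearly optimal extensions can be chosen measurably.

Suppose that $F|_E=f$. Take $F_j\in C_c^\infty$ with $\sum\|F_j-F\|<\infty$. Then $F_j\to f$ on $E\setminus Z$, where $Z$ has capacity zero. Take $H_j\ge1$ near $Z$ with $\sum\|H_j\|<\infty$. By Lemma \ref{slice}, these properties of $F_j-F$ and $H_j$ pass to almost every slice. Therefore $(\cS F)^\tau$ extends $f\circ\tau$ for a.e.\ $\tau$. This gives the right-hand inequality.

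Conversely, let $G\in\W$ be such that $G^\tau$ extends $f\circ\tau$ for a.e.\ $\tau$, and let $\mu$ be as in the third fact. By Lemma \ref{slice}, $\cA^*\mu=(\mu^\tau)$ belongs to $\W^*=L^q(\Omega;W_k^*)$. On test functions, $\cA^*\mu$ is integration against $d\mu\,d\omega$. Hence almost every $\mu^\tau$ is a positive measure with compact support in $\tau^{-1}E$, and $d\mu^\tau d\tau=d\mu\,d\omega$. It follows that
$$\langle\mu,\cA G\rangle=\int\langle\mu^\tau,G^\tau\rangle\,d\tau=\iint f\circ\tau\,d\mu^\tau d\tau=\int f\,d\mu.$$
So $\cA G$ extends $f$, which gives the left-hand inequality. \hfill$\qed$

\section{Proof of Theorem \ref{thmL}}

In this section $\cP$ is the space of polynomials on $\R^n$ of degree less than $m$, and $\alpha=|1/2-1/p|$. Note that $\dim\cP\le Cn^{m-1}$.

\subsection{The upper bound}
Fix $E$, and let $M=\{F\in W_n:F|_E=0\}$. For $R\ge1$, give $W_n$ the norm
$$\|F\|_R=\Bigl(\sum_{l\le m}\|R^{l-m}\nabla^lF\|_p^p\Bigr)^{1/p}.$$
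By Theorem \ref{thmM} and dilation, there is a projection $\Pi_R$ onto $M$ of norm at most $C$. Let $\chi_R=\chi(\cdot/R)$, where $\chi\in C_c^\infty$ equals $1$ on the unit ball.

Lewis \cite{Le} proved that any $D$-dimensional subspace of an $L^p$ space is the range of a projection of norm at most $D^\alpha$. Our normed space embeds isometrically in an $L^p$ space, because Euclidean spaces do. So there is a projection $\Lambda_R$ onto $(I-\Pi_R)(\chi_R\cP)$ of norm at most $Cn^{(m-1)\alpha}$. Let $S_R=(I-\Lambda_R)(I-\Pi_R)$. Then $S_R$ vanishes on $M+\chi_R\cP$, and $I-S_R$ takes values in that space.

For $F\in L^{m,p}(\R^n)$, set $U_RF=\nabla^mS_R(\chi_RF)$. Since $U_R$ vanishes on $\cP$, the Poincar\'e inequality shows that the operators $U_R:L^{m,p}\to L^p$ are bounded uniformly in $R$ (by a constant depending on $n$). Let $UF$ be the weak limit of $U_RF$ along an ultrafilter, as $R\to\infty$. If $F\in C_c^\infty$, then $\|\chi_RF\|_R\to\|\nabla^mF\|_p$. Test functions are dense for the seminorm of $L^{m,p}$, so
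\begin{equation}\label{U}
\|UF\|_p\le Cn^{(m-1)\alpha}\|\nabla^mF\|_p\qquad(\text{all }F\in L^{m,p}).
\end{equation}
Also, $UF=0$ whenever $F|_E=0$.

We claim that $\nabla^mF-UF=\nabla^mG$ for some $G\in L^{m,p}$ with $G|_E=0$. For an open ball $B$ centered at $0$, let $M_B$ be the closed subspace of $W^{m,p}(B)$ consisting of the functions that vanish on $E\cap B$. On $W^{m,p}(B)$ the operator $\nabla^m$ has closed range and finite-dimensional kernel, so $\nabla^mM_B$ is closed in $L^p(B)$. It contains $\nabla^mF-U_RF$ for large $R$, and hence contains $\nabla^mF-UF$.

Thus the solutions $G\in M_B$ form a nonempty finite-dimensional affine space. Restriction from a larger ball to a smaller one is injective on these spaces, so it is bijective once the balls are large enough. The claim follows.

Take an algebraic basis $(F_i|_E)$ of $L^{m,p}(E)$, let $G_i$ be given by the claim, and set $T(F_i|_E)=F_i-G_i$. Then $(Tf)|_E=f$, and $\nabla^mTf=UF$ for every extension $F$ of $f$. The upper bound now follows from \eqref{U}.

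\subsection{The lower bound}
We may assume that $m\ge2$ and $n>\max(mp,4m)$. Let $A>A(m,n,p)$. We first show that, for every finite $X\subseteq\R^n$,
\begin{equation}\label{proj}
\text{there is a projection of $\ell^p(X)$ onto $\cP|_X$ of norm at most $1+2A$.}
\end{equation}

Since $n>mp$, the Sobolev inequality gives $L^{m,p}=\dot W\oplus\cP$, where $\dot W$ is the completion of $C_c^\infty$. Let $B$ be the open unit ball, and let
$$\kappa=\inf\{\|\nabla^m\psi\|_p:\psi\in\dot W,\ \psi=1\text{ on }B\}>0.$$
Fix such a $\psi$ with compact support and $\|\nabla^m\psi\|_p\le2\kappa$. By the Hahn--Banach theorem, there is $\mu\in\dot W^*$ of norm $1/\kappa$ such that $\mu(\psi)=1$ and $\mu(F)$ depends only on $F|_B$. In particular, $\mu$ extends to $L^{m,p}$. On $\dot W$ we have $\mu(F)=\int\Phi\cdot\nabla^mF$, where $\|\Phi\|_q=1/\kappa$.

For large $R$, let $E_R=RX+B$, and define
$$I_Ru=\sum_{x\in X}u(x)\psi(\cdot-Rx),\qquad(J_RF)(x)=\mu\bigl(F(Rx+\cdot)\bigr)\quad(x\in X).$$
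Then $\|\nabla^mI_Ru\|_p\le2\kappa\|u\|_p$, $J_RI_R=I$, and $J_R\cP\subseteq\cP|_X$. The translates $\Phi(\cdot-Rx)$ become disjoint in $L^q$ as $R\to\infty$, so the norm of $J_R$ on $\dot W$ is at most $1/\kappa+o(1)$.

Let $T_R$ be an extension operator for $L^{m,p}(E_R)$ with norm $A$. Write $T_R(I_Ru|_{E_R})=F+P$ with $F\in\dot W$ and $P\in\cP$, and set $S_Ru=J_RF$. Then $\|S_R\|\le2A+o(1)$ and $u-S_Ru=J_RP\in\cP|_X$. If $u=P_0|_X$ with $P_0\in\cP$, then $I_Ru$ agrees on $E_R$ with
$$P_0(\cdot/R)+\sum_{x\in X}\psi(\cdot-Rx)\bigl(P_0(x)-P_0(\cdot/R)\bigr),$$
whose seminorm is $O(1/R)$. Hence $S_Ru\to0$ for such $u$. Any limit point of $I-S_R$ satisfies \eqref{proj}.

It remains to choose $X$. Take $N=4^d$ with $(m-1)N\le n<4(m-1)N$. Let $G=\Z_2^d\times\Z_2^d$, with characters $\chi_\xi(g)=(-1)^{\xi\cdot g}$, and let $\Lambda=\{\xi=(\xi',\xi''):\xi'\cdot\xi''=0\bmod2\}$. Let $\pi$ be the orthogonal projection onto the span of $\{\chi_\xi:\xi\in\Lambda\}$. The involution $2\pi-I$ maps $\delta_0$ to
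$$N^{-1}\sum_\xi(-1)^{\xi'\cdot\xi''}\chi_\xi,$$
a function of constant modulus $N^{-1/2}$. Hence $\|2\pi-I\|\ge N^\alpha$ on $\ell^p(G)$, and so $\|\pi\|\ge N^\alpha/3$.

Let $X$ be the image of the group $(\{\pm1\}\times G)^{m-1}$ under the injective map
$$(\epsilon_j,g_j)_{j}\longmapsto\bigl(\epsilon_j\chi_\xi(g_j)\bigr)_{1\le j\le m-1,\ \xi\in\Lambda}\in\R^{(m-1)\#\Lambda}\subseteq\R^n.$$
The space $\cP|_X$ is spanned by characters of this group. Averaging the projection in \eqref{proj} over the group, we see that the orthogonal projection onto $\cP|_X$ has norm at most $1+2A$ on $\ell^p(X)$.

A monomial of degree less than $m$ that is odd in every $\epsilon_j$ contains exactly one coordinate for each $j$. So the orthogonal projection maps $\prod_j\epsilon_ju(g_j)$ to $\prod_j\epsilon_j(\pi u)(g_j)$. Therefore
$$3A\ge\|\pi\|^{m-1}\ge c\,n^{(m-1)\alpha}.$$
Theorem \ref{thmL} follows. \hfill$\qed$

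\section{Proof of Lemma \ref{fixed}}

From now on $n$ is fixed, and constants may depend on it. We write $\|F\|$ for the norm of $W^{m,p}(\R^n)$. Let $\lambda=2^m$ and $Q=[0,m+3]^n$. In this section $\cP$ is the space of polynomials of degree \emph{at most} $m$, normed by $|P|=\max_{y\in Q}|P(y)|$.

Let $\xi_1,\xi_2,\dots$ be independent random vectors, each a sum of $m+3$ independent uniform points of $\{0,1\}^n$. Then $\mathbf x=\sum_j2^{-j}\xi_j$ is a sum of $m+3$ independent uniform points of $[0,1]^n$. Its density $\phi$ belongs to $C^{m+1}$, is supported in $Q$, and satisfies $\sum_{\nu\in\Z^n}\phi(\cdot-\nu)=1$.

Fix $J\ge1$. Let $\cT$ be the tree whose vertices at level $j\le J$ are the possible values $v$ of $(\xi_1,\dots,\xi_j)$. In any rooted tree, we write $o$ for the root and $\hat v$ for the parent of $v$. We identify a function $(g_v)$ on $\cT$ with an adapted sequence of random variables $(g_j)_{j=0}^J$. Let $\E_j$ be the conditional expectation given $\xi_1,\dots,\xi_j$, and let
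$$\|g\|_{s,r}=\bigl\|\bigl(\textstyle\sum_j|g_j|^r\bigr)^{1/r}\bigr\|_{L^s(\Pb)}\qquad(0<r\le\infty).$$
For $v$ at level $j\ge1$ and $P\in\cP$, set $(A_vP)(y)=\lambda P((\xi_j+y)/2)$. Then $\|A_v\|\le\lambda$ and $A_v1=\lambda$. For $X:\cT\to\cP$, set $\partial X_o=X_o$ and $\partial X_v=X_v-A_vX_{\hat v}$.

\begin{lem}\label{square}
Let $K\ge1$. Suppose that each leaf $v$ carries a seminorm $N_v$ on $\cP$ with $N_v(P)\le KN_v(1)|P|$. Write $\|X\|_N=\|N_J(X_J)\|_{L^p(\Pb)}$. Then there is a linear map $T$ such that, for all $X,Y:\cT\to\cP$,
$$\|\partial TX\|_{p,2}+\|X-TX\|_N\le C\bigl(\|\partial Y\|_{p,2}+\|X-Y\|_N\bigr).$$
Here $C$ depends only on $m,n,p,K$.
\end{lem}

We assume Lemma \ref{square} for the moment and prove Lemma \ref{fixed}. For $v$ at level $j$, define
$$\rho_v(y)=\sum_{i\le j}2^{-i}\xi_i+2^{-j}y,\qquad Q_v=\rho_v(Q),\qquad\phi_v=2^{jn}\Pb(v)\,\phi\circ\rho_v^{-1}.$$
Since $\phi_v$ is the density of $\mathbf x$ on the event $v$, it is the sum of the $\phi_t$ over the children $t$ of $v$. The point $\rho_v(0)\in2^{-j}\Z^n$ takes each value with probability at most $2^{-jn}$. Hence
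\begin{equation}\label{overlap}
\sum_{v\text{ at level }j}2^{jn}\Pb(v)1_{Q_v}\le C.
\end{equation}

Set $F_v=\lambda^jF\circ\rho_v$, and let $(\cD F)_v$ be the $L^2(Q)$-orthogonal projection of $F_v$ onto $\cP$. In the other direction, set
\begin{equation}\label{synth}
\cR X=\sum_{v\text{ leaf}}\lambda^{-J}\phi_v\cdot(X_v\circ\rho_v^{-1})=\sum_{j=0}^J\ \sum_{v\text{ at level }j}\lambda^{-j}\phi_v\cdot(\partial X_v\circ\rho_v^{-1}).
\end{equation}
We claim that
\begin{equation}\label{DR}
\|\partial\cD F\|_{p,2}\le C\|F\|\qquad\text{and}\qquad\|\cR X\|\le C\|\partial X\|_{p,2}.
\end{equation}

Let $F=\sum_{i\ge0}\Delta_iF$ be a Littlewood--Paley decomposition, and put $f_i=2^{im}|\Delta_iF|+2^{-i}|\nabla^{m+1}\Delta_iF|$. Recall that the $L^p(\ell^2)$ norms of $(f_i)$ and of $(2^{im}\Delta_iF)$ are comparable to $\|F\|$, and that the Hardy--Littlewood maximal operator $\cM$ is bounded on $L^s(\ell^2)$ for $1<s<\infty$ (see \cite{Tr}). For $j\ge1$,
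$$|(\partial\cD F)_v|\le C\inf_{P\in\cP}\|F_{\hat v}-P\|_{L^1(Q)}\le C\sum_i2^{-|i-j|}\cM f_i(x)\qquad(x\in Q_v).$$
Take $x=\mathbf x$, which has bounded density. Since the root term is at most $C\|F\|$, we get the first half of \eqref{DR}.

Next, let $G_j$ be the level $j$ sum in \eqref{synth}, and let $g_j=\sum_v2^{jn}\Pb(v)|\partial X_v|1_{Q_v}$, summed over level $j$. Then $2^{jm}|G_j|+2^{-j}|\nabla^{m+1}G_j|\le Cg_j$, so that $2^{im}|\Delta_iG_j|\le C2^{-|i-j|}\cM g_j$. Thus $\|\cR X\|\le C\|g\|_{L^p(\ell^2)}$. Finally, $\int g_j|h|\le C\,\E\bigl(|\partial X_j|\,\cM h(\mathbf x)\bigr)$ for every $h$. By duality, $\|g\|_{L^p(\ell^2)}\le C\|\partial X\|_{p,2}$. This proves \eqref{DR}.

The first sum in \eqref{synth} makes sense for arbitrary $X_v\in W^{m,p}(Q)$. By \eqref{overlap} and Jensen's inequality,
\begin{equation}\label{jensen}
\|\cR X\|^p\le C\,\E\|X_J\|^p_{W^{m,p}(Q)}.
\end{equation}
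Let $\epsilon_J(F)^p=\E\|F_J-(\cD F)_J\|^p_{W^{m,p}(Q)}$. By \eqref{overlap} and the Poincar\'e inequality, $\epsilon_J(F)\le C\min(\|\nabla^mF\|_p,2^{-J}\|\nabla^{m+1}F\|_p)$. By density, $\epsilon_J(F)\to0$ as $J\to\infty$, for every $F\in W^{m,p}$. Moreover, $\|\cR\cD F-\phi F\|\le C\epsilon_J(F)$ by \eqref{jensen}.

Now let $M$ be a module, and set
$$N_v(P)=\inf\{\|P-G_v\|_{W^{m,p}(Q)}:G\in M\}.$$
Since $M$ is a module, $N_v(P)\le CN_v(1)|P|$ and $\phi_vM\subseteq M$. Hence \eqref{jensen} gives $\dist(\cR X,M)\le C\|X\|_N$. Also, $\|\cD F\|_N\le\epsilon_J(F)$ when $F\in M$.

For $t\ge1$, apply Lemma \ref{square} to the seminorms $tN_v$, and let $\Pi_{t,J}=\cR(I-T)\cD$. The choice $Y=X$ shows that
$$\|\Pi_{t,J}F\|\le C\|F\|\qquad\text{and}\qquad\dist(\Pi_{t,J}F,M)\le C\|F\|/t.$$
The choice $Y=0$ shows that $\|\Pi_{t,J}F-\phi F\|\le Ct\,\epsilon_J(F)$ for $F\in M$. Take weak operator limit points, first as $J\to\infty$ and then as $t\to\infty$. We obtain an operator $\Pi_0:W^{m,p}\to M$ of norm at most $C$, with $\Pi_0F=\phi F$ on $M$.

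In the same way we obtain operators $\Pi_\nu$ for the translates $\phi(\cdot-\nu)$, $\nu\in\Z^n$. Let $\chi_\nu=\chi(\cdot-\nu)$, where $\chi\in C_c^\infty$ equals $1$ on $Q$. Then $\Pi F=\sum_\nu\chi_\nu\Pi_\nu(\chi_\nu F)$ is a projection onto $M$ of norm at most $C$. This proves Lemma \ref{fixed}, given Lemma \ref{square}.

\subsection{Weighted trees}
We shall reduce Lemma \ref{square} to a problem in which the energy is a sum over the vertices. Give $\R^D$ the maximum norm. A \underline{system} consists of a finite rooted tree, weights $w_v>0$, $D\times D$ matrices $A_v$ ($v\ne o$), and linear maps $B_v$ from $\R^D$ to finite-dimensional seminormed spaces $Z_v$.

Given an initial state $x\in\R^D$ and a function $Y$ from the tree to $\R^D$, we write $Y_o^-=x$, $Y_v^-=A_vY_{\hat v}$ and $\partial Y=Y-Y^-$. The \underline{energy} of $Y$, for data $f_v\in Z_v$, is
$$\cE(x,f,Y)=\sum_v\bigl(w_v|\partial Y_v|^p+\|B_vY_v-f_v\|^p\bigr).$$
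The system is $C$-\underline{solvable} if there is a linear map $(x,f)\mapsto Y$ such that $\cE(x,f,Y)\le C\min\cE(x,f,\cdot)$. It is enough to treat $x=0$, because we can subtract the solution of $\partial Y=0$ with initial state $x$.

The system is $K$-\underline{triangular} if $A_v=\Lambda+U_v+R_v$, where
\begin{itemize}
\item $\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_D)$, with each $\lambda_i\in\{1,2,4,\dots,2^m\}$;
\item $\|U_v\|\le K$, and $(U_v)_{ij}=0$ unless $\lambda_i>\lambda_j$;
\item $\sum\|R_v\|\le K$ along every branch (path from the root to a leaf).
\end{itemize}

\begin{lem}\label{tree}
Every $K$-triangular system is $C$-solvable, where $C$ depends only on $D,K,m,p$.
\end{lem}

In the monomial basis of $\cP$, the maps $A_v$ of Lemma \ref{square} have this form, with $R_v=0$.

\subsection{Proof of Lemma \ref{square}}
Here constants may depend on $K$. We may assume that $b_v:=N_v(1)>0$ at each leaf; otherwise replace $N_v$ by $N_v+\epsilon|\cdot|$ and take a limit point of the resulting operators.

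We use two classical martingale inequalities. The Garsia--Neveu lemma \cite{Ga} says that for adapted $g\ge0$ and $1\le s<\infty$,
\begin{equation}\label{GN}
\E_j\sum_{i\ge j}g_i\le\E_jG\ \text{ for all }j\quad\Longrightarrow\quad\|g\|_{s,1}\le s\|G\|_s.
\end{equation}
Stein's inequality \cite[Chapter IV]{St1} says that $\|(\E_jg_j)\|_{p,2}\le C\|g\|_{p,2}$ for arbitrary random variables $g_j$.

\medskip\noindent\emph{Step 1: A scalar recursion.}
Define $\theta_v\in(0,1)$, starting from the leaves, by
$$\Bigl(\frac{\theta_J}{1-\theta_J}\Bigr)^{p-1}=b^p,\qquad\Bigl(\frac{\theta_j}{1-\theta_j}\Bigr)^{p-1}=\lambda^p\,\E_j\theta_{j+1}^{p-1}.$$
One may think of $\theta_v^{p-1}$ as a relative capacity of $Q_v$. Set $\gamma_j=\lambda\theta_j(\theta_{j-1}^{-1}-1)$. Then
\begin{equation}\label{ident}
\E_{j-1}\gamma_j^{p-1}=\lambda^{-1},\qquad\E_{j-1}(\gamma_j^p/\theta_j)=\theta_{j-1}^{-1}-1,\qquad\theta_J^{-1}-1=b^{-q}.
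\end{equation}
Let $s\in\{p,q\}$ and $r=\min(1,s/q)$. For adapted $g\ge0$, define
\begin{equation}\label{rec}
y_0=\theta_0g_0,\qquad y_j=\gamma_j^{p/s}y_{j-1}+\theta_jg_j.
\end{equation}
We claim that
\begin{align}
\|y\|_{s,s}^s+\E(b^{-q}y_J^s)&\le s\sum_j\E(y_j^{s-1}g_j),\label{y1}\\
\|y\|_{s,r}&\le C\bigl(\|y\|_{s,s}+\|\theta g\|_{s,r}\bigr).\label{y2}
\end{align}
By convexity, $y_j^s\le\gamma_j^py_{j-1}^s+sy_j^{s-1}\theta_jg_j$. Divide by $\theta_j$, take expectations, use \eqref{ident} and sum over $j$. This gives \eqref{y1}.

Since $pr/s\le p-1$, Jensen's inequality and \eqref{ident} give
$$\E_{j-1}y_j^r\le\lambda^{-qr/s}y_{j-1}^r+\E_{j-1}(\theta_jg_j)^r.$$
Hence $\E_j\sum_{i\ge j}y_i^r\le C\,\E_j\bigl(\max_iy_i^r+\sum_i(\theta_ig_i)^r\bigr)$. Now \eqref{GN}, with exponent $s/r$, gives \eqref{y2}.

\medskip\noindent\emph{Step 2: Heavy vertices.}
From now on $r=\min(1,p-1)$. Fix numbers $1-\lambda^{-1}<\theta'<\theta''<1-\lambda^{-q}$. Call $v$ \underline{heavy} if $\theta_v\ge\theta'$. Let $L\ge1$ be an integer, to be chosen in Step 4 in terms of $m,n,K$.

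Let $\cG$ be the set of vertices $v$ of level at most $J-L$ such that $v$ and all its descendants within $L$ levels are heavy. Let $\cB$ consist of the root and of all $v$ such that $v\notin\cG$ or $\hat v\notin\cG$. Put $\omega=\theta^r1_\cB$. We claim that
\begin{equation}\label{carl}
\|\omega g\|_{s,1}\le C_s\|g\|_{s,\infty}\qquad(g\ge0\text{ adapted},\ 1\le s<\infty).
\end{equation}

Let $\beta=\min(\theta,\theta'')^r$. If $\theta_j\le\theta''$, then
$$\E_j\theta_{j+1}^{p-1}\le\lambda^{-p}(1-\theta'')^{1-p}\,\theta_j^{p-1},$$
and the factor on the right is less than $1$. So $\E_j\beta_{j+1}\le(1-c)\beta_j$ in this case. It follows that $\beta$ is a supermartingale.

Suppose that $v\notin\cG$ has level $j\le J-L$. Either $\theta_v\le\theta''$, or $\theta_v>\theta''$ and $v$ has a descendant within $L$ levels where $\theta<\theta'$. Transition probabilities are bounded below, so in both cases $\beta_j-\E_j\beta_{j+L}\ge c\,\theta_j^r$ at $v$. Telescoping gives $\E_j\sum_{i\ge j}(\theta^r1_{\cT\setminus\cG})_i\le C$. The definition of $\theta$ shows that $\theta_v\le C\theta_{\hat v}$. Therefore $\E_j\sum_{i\ge j}\omega_i\le C$.

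Apply this bound at the first time $i\ge j$ for which $g_i>t$, and integrate in $t$. We get $\E_j\sum_{i\ge j}\omega_ig_i\le C\,\E_j\max_ig_i$. So \eqref{carl} follows from \eqref{GN}.

\medskip\noindent\emph{Step 3: A smoothing operator.}
Let $\mathcal Y$ be the space of all $Y:\cT\to\cP$ such that $\partial Y$ is supported in $\cB$. We construct a linear map $S:\mathcal Y\to\mathcal Y$ with
\begin{equation}\label{push}
\|\partial SY\|_{p,1}+\|Y-SY\|_N\le C\|\partial Y\|_{p,\infty}.
\end{equation}
Let $\tilde\theta_v=1$ if $v$ is heavy, and $\tilde\theta_v=\theta_v$ otherwise. Define $Z$ from the root downward by
$$Z_v=(1-\tilde\theta_v)(Z_v^-+\partial Y_v),\qquad\text{where }Z_o^-=0,\ Z_v^-=A_vZ_{\hat v}.$$
Set $SY=Y-Z$. Then $(\partial SY)_v=\tilde\theta_v(Z_v^-+\partial Y_v)$. This vanishes if $v\notin\cB$, because $\hat v$ is then heavy.

Let $y$ be given by \eqref{rec}, with $s=p$ and $g=|\partial Y|$. By induction, $|Z_v^-+\partial Y_v|\le y_v/\theta_v$. Thus $|\partial SY|\le Cy$ and $N_J(Z_J)^p\le Cb^{-q}y_J^p$. By \eqref{carl}, $\|\theta g\|_{p,r}\le C\|g\|_{p,\infty}$. By H\"older's inequality, the right side of \eqref{y1} is at most $p\|g\|_{p,\infty}\|y\|_{p,r}^{p-1}$. Inserting these bounds in \eqref{y2} gives $\|y\|_{p,r}\le C\|g\|_{p,\infty}$. Together with \eqref{y1}, this proves \eqref{push}.

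\medskip\noindent\emph{Step 4: Recovering $Y$ on $\cG$.}
Let $X,Y$ be arbitrary. Set $u=|\partial Y|$ and $\Sigma=\|u\|_{p,2}+\|X-Y\|_N$. We construct polynomials $a_v$ ($v\in\cG$), depending linearly on $X$ and not on $Y$, such that
\begin{equation}\label{pull}
\|(a-Y)1_\cG\|_{p,2}\le C\Sigma.
\end{equation}

Define $z_J=u_J+N_J(X_J-Y_J)/b$ and $z_j=u_j+\E_j(\gamma_{j+1}^{p-1}z_{j+1})$. For adapted $g\ge0$, let $y$ be given by \eqref{rec} with $s=q$. Then \eqref{y1} and \eqref{y2} give $\|y\|_{q,1}+\|y_J/b\|_q\le C\|g\|_{q,1}$. Summing by parts, we find
$$\sum_j\E(\theta_jz_jg_j)=\sum_j\E(y_ju_j)+\E\bigl(b^{-1}y_JN_J(X_J-Y_J)\bigr)\le C\Sigma\|g\|_{q,1}.$$
The resulting inequality also holds for non-adapted $g\ge0$, since $\|(\E_jg_j)\|_{q,1}\le q\|g\|_{q,1}$ by \eqref{GN}. By duality, $\|\theta z\|_{p,\infty}\le C\Sigma$.

Let $\zeta=\theta^{p-1}z$ at heavy vertices and $\zeta=0$ elsewhere, and let $\eta=(\lambda(1-\theta'))^{p-1}<1$. On $\cG$ we have $\zeta_j\le u_j+\eta\,\E_j\zeta_{j+1}$, and off $\cG$ we have $\zeta\le C\omega\theta z$. Hence
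$$\zeta_j\le\sum_{i\ge0}\eta^i\,\E_j(u+C\omega\theta z)_{j+i}.$$
Stein's inequality and \eqref{carl} now give $\|\zeta\|_{p,2}\le C\Sigma$.

At each leaf, choose a linear functional $\ell_v$ on $\cP$ with $\ell_v(1)=1$ and $|\ell_v|\le N_v/b_v$. Set $\alpha_J=\ell_J(X_J)$, and then
$$\ell_j(P)=\E_j\bigl(\gamma_{j+1}^{p-1}\ell_{j+1}(A_{j+1}P)\bigr),\qquad\alpha_j=\E_j\bigl(\gamma_{j+1}^{p-1}\alpha_{j+1}\bigr).$$
By \eqref{ident} and induction, $\ell_j(1)=1$, $\|\ell_j\|\le K$, and $|\alpha_j-\ell_j(Y_j)|\le K(z_j-u_j)$.

Let $v\in\cG$ have level $j$, and let $t$ range over its descendants at level $j+L$. The product of the maps $A$ along the path from $v$ to $t$ has the form $(A_{tv}P)(y)=\lambda^LP(x_t+2^{-L}y)$, and the points $x_t$ form a $C2^{-L}$-net in $Q$. Thus
$$|\lambda^{-L}\ell_t(A_{tv}P)-P(x_t)|\le C2^{-L}|P|,$$
with constants independent of $L$. We fix $L$ so large that $\max_t|\ell_t(A_{tv}P)|\ge\lambda^L|P|/2$. The map $P\mapsto(\ell_t(A_{tv}P))_t$ then has a linear left inverse of norm at most $C$. Let $a_v$ be its value at $(\alpha_t)_t$. Then
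$$|a_v-Y_v|\le C\max_t|\alpha_t-\ell_t(A_{tv}Y_v)|\le C\sum_{i=1}^L\E_j\zeta_{j+i}.$$
One more use of Stein's inequality gives \eqref{pull}.

\medskip\noindent\emph{Step 5: Conclusion.}
Apply Lemma \ref{tree} with $w_v=\Pb(v)$ on $\cB$ and $w_v=t$ elsewhere. Here $B_v$ is the identity map into $(\cP,\Pb(v)^{1/p}N_v)$ at the leaves, and $Z_v=0$ at the other vertices. Taking a limit point as $t\to\infty$, we get a linear map $T_0$ with values in $\mathcal Y$ such that
\begin{equation}\label{T0}
\|\partial T_0X'\|_{p,p}+\|X'-T_0X'\|_N\le C\bigl(\|\partial Y'\|_{p,p}+\|X'-Y'\|_N\bigr)
\end{equation}
for all $X'$ and all $Y'\in\mathcal Y$.

Define $T_1X$ by $\partial T_1X=\partial a$ off $\cB$ and $\partial T_1X=0$ on $\cB$. Set
$$T=T_1+ST_0(I-T_1).$$
Let $Y_1=Y+(a-Y)1_\cG$. Then $Y_1=Y$ at the leaves, and $\|\partial Y_1\|_{p,2}\le C\Sigma$ by \eqref{pull}. Off $\cB$ we have $\partial Y_1=\partial T_1X$. Hence $\|\partial T_1X\|_{p,2}\le C\Sigma$ and $Y_1-T_1X\in\mathcal Y$.

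Take $X'=X-T_1X$ and $Y'=S(Y_1-T_1X)$. By \eqref{push}, the right side of \eqref{T0} is at most $C\Sigma$. Applying \eqref{push} to $T_0X'$, we obtain $\|\partial TX\|_{p,2}+\|X-TX\|_N\le C\Sigma$. \hfill$\qed$

\subsection{Proof of Lemma \ref{tree}}
Here constants may depend on $D,K,m,p$, except that $C_1$ denotes constants depending only on $D$ and $p$. Steps 1 and 2 apply to arbitrary systems.

Write $u\le v$ if $u$ lies on the path from $o$ to $v$, and let $\cT_v=\{t:t\ge v\}$. Let $V_v(x)^p$ be the least energy on $\cT_v$ with initial state $x$ and with $f=0$. Then $V_v$ is a seminorm. A function $h$ that attains this least energy is called a \underline{minimizer}.

A \underline{piece} is a connected set $\cC$ of vertices. Its \underline{exits} are the vertices $t\notin\cC$ with $\hat t\in\cC$. We regard $\cC$ as a system: we keep the terms of the energy with $v\in\cC$, and add a term $V_t(Y_t^--a_t)^p$ for each exit $t$. The vectors $a_t\in\R^D$ are new data; formally, we enlarge $Z_{\hat t}$. This operation preserves the seminorms $V_v$, and minimizers restrict to minimizers. Passing to a piece of a piece is the same as passing to it directly. A partition into pieces is \underline{short} if every branch meets at most $C$ pieces.

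A subspace of dimension at most $D$ of a normed space is the range of a projection of norm at most $D$. So a seminorm in $(x,f)$ can be minimized over $x\in\R^D$, up to a factor $D+1$, by a linear function of $f$. In particular, a system with one vertex is $C_1$-solvable.

\medskip\noindent\emph{Step 1: Minimizers.}
Let $h$ be a minimizer, and put $\nu_v=w_v|\partial h_v|^p+\|B_vh_v\|^p$. Multiply $h$ by $1-t$ on $\cT_v$. This replaces $\partial h_v$ by $(1-t)\partial h_v-th_v^-$, and cannot lower the energy. Letting $t\downarrow0$, we obtain
\begin{equation}\label{flux}
\nu(\cT_v):=\sum_{u\ge v}\nu_u\le w_v|\partial h_v|^{p-1}|h_v^-|.
\end{equation}
Let $\sigma_v=|\partial h_v|/|h_v^-|$, with $\sigma_v=1$ if $h_v^-=0$. By \eqref{flux}, $\sigma_v\le1$ and $\nu_v\ge\sigma_v\nu(\cT_v)$. Hence $\sum_{\hat t=v}\nu(\cT_t)\le e^{-\sigma_v}\nu(\cT_v)$. By iteration, at most a fraction $\epsilon$ of the energy of $h$ lies outside the piece
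\begin{equation}\label{corona}
\cC^h=\Bigl\{v:\sum_{u<v}\sigma_u\le\log(1/\epsilon)\Bigr\}.
\end{equation}

We also have a Hardy inequality. If $\psi\ge0$ and $\Psi_v=\sum_{u\le v}\psi_u$, then
\begin{equation}\label{hardy}
\sum_v\nu_v\Psi_v^p\le p^p\sum_vw_v\psi_v^p|h_v^-|^p.
\end{equation}
Indeed, the left side is at most $p\sum_u\psi_u\Psi_u^{p-1}\nu(\cT_u)$. By \eqref{flux} and H\"older's inequality, this is at most $p\bigl(\sum w_u\psi_u^p|h_u^-|^p\bigr)^{1/p}\bigl(\sum\nu_u\Psi_u^p\bigr)^{1/q}$.

\medskip\noindent\emph{Step 2: Gluing.}
For each vertex $s$, choose a set $\Xi_s$ of at most $C_1$ vectors that represent a $\frac14$-net of the unit sphere of $(\R^D/\ker V_s,V_s)$, including an Auerbach basis. For each $x\in\Xi_s$, fix a minimizer $h^x$ on $\cT_s$ with initial state $x$. Its energy is $1$.

Suppose that the tree is partitioned into $C$-solvable pieces $\cC_s$, where $s$ denotes the root of $\cC_s$. We claim that the whole system is $C'$-solvable in either of these cases:
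\begin{itemize}
\item[(a)] the partition is short;
\item[(b)] for all $s$ and $x\in\Xi_s$, the energy of $h^x$ outside $\cC_s$ is at most $\epsilon$. Here $\epsilon>0$ is a small constant depending only on $D$ and $p$.
\end{itemize}

In case (a) put $\eta=1$. In case (b) let $\eta=\eta(D,p)$ be small, and put $\epsilon=\min(\eta,\eta^{1/(p-1)})$. Let $\cE_s$ be the part of the original energy carried by $\cC_s$. Below, $t$ runs over the exits of $\cC_s$. Define
$$\cL_s^\eta(x)=\min_Y\Bigl[\cE_s(x,f,Y)+\eta\sum_tV_t(Y_t^--a_t)^p\Bigr].$$
When $f$ and the $a_t$ vanish, this equals $\tilde V_s(x)^p$ for a seminorm $\tilde V_s\le V_s$.

We first show that $V_s\le4\tilde V_s$. In case (a) the two seminorms are equal. In case (b), let $x\in\Xi_s$, and let $Y$ have initial state $x$. Let $\beta_1^p=\cE_s(x,0,Y)$ and $\beta_2^p=\sum_tV_t(Y_t^-)^p$, and let $\alpha_1,\alpha_2$ be the same quantities for $h^x$. By minimality of $h^x$, every convex combination of $\alpha$ and $\beta$ has $\ell^p$ norm at least $1=\|\alpha\|_p$. Differentiating at $\alpha$, we get
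$$1\le\alpha_1^{p-1}\beta_1+\alpha_2^{p-1}\beta_2\le\beta_1+\eta^{1/p}\beta_2.$$
So $\tilde V_s\ge\frac12$ on the net, and $\tilde V_s\ge\frac14$ on the unit sphere of $V_s$.

Working upward from the leaves, choose $a_s$, linear in $f$, with $\cL_s^\eta(a_s)\le C_1\min\cL_s^\eta$. By the triangle inequality and the bound just proved, $V_s(x-a_s)^p\le C_1\cL_s^\eta(x)$ for all $x$. Let $Y^*$ minimize $\cE(0,f,\cdot)$. Write $\cE_s^*$ for its energy on $\cC_s$, and $e_s=V_s((Y^*)_s^--a_s)^p$. Then
$$e_s\le C_1\Bigl(\cE_s^*+\eta\sum_te_t\Bigr),\qquad\cL_s^1(a_s)\le C_1\Bigl(\cE_s^*+e_s+\sum_te_t\Bigr).$$
In case (a) we iterate the first inequality boundedly many times. In case (b) we sum it over $s$, having chosen $C_1\eta\le\frac12$. Either way,
\begin{equation}\label{est}
\sum_s\bigl(e_s+\cL_s^1(a_s)\bigr)\le C\,\cE(0,f,Y^*).
\end{equation}

Let $H_s$ be the linear map that sends each Auerbach vector $x$ to $h^x$, and each $x\in\ker V_s$ to the minimizer of zero energy. Then
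$$\cE_s(x,0,H_sx)\le C_1V_s(x)^p,\qquad\sum_tV_t((H_sx)_t^-)^p\le C_1\eta V_s(x)^p.$$
Let $Y^s$ be the linear solution on $\cC_s$ with initial state $a_s$ and data $f,(a_t)$. Working downward from $Y_o^-=0$, set
$$Y=Y^s+H_s(Y_s^--a_s)\quad\text{on }\cC_s.$$
This is linear in $f$. Let $g_s=V_s(Y_s^--a_s)^p$. The energy of $Y$ on $\cC_s$ is at most $C(\cL_s^1(a_s)+g_s)$. Moreover,
$$g_o=e_o,\qquad\sum_tg_t\le C\cL_s^1(a_s)+C_1\eta\,g_s.$$
Iterating or summing as before, and using \eqref{est}, we get $\cE(0,f,Y)\le C\,\cE(0,f,Y^*)$. This proves the claim.

\medskip
We now prove the lemma by induction on $D$. The case $D=0$ is trivial. Let $\delta>0$ be a small constant, depending only on $m$.

\medskip\noindent\emph{Step 3: Reduction to $R_v=0$ and $\|U_v\|\le\delta$.}
Let $\delta'\ll\delta$. Multiplying the $i$-th coordinate by a large negative power of $\lambda_i$, we arrange that $\|U_v\|\le\delta'$. By (a), we may pass to the pieces of a short partition and assume that $\sum\|R_v\|\le\delta'$ along every branch.

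Split any matrix as $M=M^++M^0+M^-$, according as $\lambda_i>\lambda_j$, $\lambda_i=\lambda_j$ or $\lambda_i<\lambda_j$ at the entry $(i,j)$. A matrix $M$ near $I$ factors smoothly as $M=G(I+W)$, with $G^+=0$ and $W=W^+$. The function $G-M^0-M^-$ vanishes when $M^-=0$, and its derivative vanishes at $M=I$. So its norm is at most $C\|M-I\|\|M^-\|$.

Let $G_o=I$, and define $G_v,W_v$ by factoring $A_vG_{\hat v}\Lambda^{-1}=G_v(I+W_v)$. Note that $\|\Lambda G^-\Lambda^{-1}\|\le\frac12\|G^-\|$. As long as $G_{\hat v}$ lies in a small fixed neighborhood of $I$, it follows that
$$\|G_v^-\|\le\tfrac34\|G_{\hat v}^-\|+C\|R_v\|,\qquad\|G_v^0-G_{\hat v}^0\|\le C\bigl(\|G_{\hat v}^-\|+\|R_v\|\bigr).$$
By induction along each branch, $\|G_v-I\|+\|W_v\|\le C\delta'$. Since $A_vG_{\hat v}=G_v(\Lambda+W_v\Lambda)$, the substitution $Y_v=G_v\tilde Y_v$ gives the desired reduction.

\medskip\noindent\emph{Step 4: Reduction to a minimizer with a dominant coordinate.}
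Starting at the root and continuing from the exits, partition the tree into the pieces
$$\cC_s=\{s\}\cup\bigcup_{x\in\Xi_s}\cC^{h^x},$$
with the notation \eqref{corona}. By (b), it is enough to solve each $\cC_s$.

Order $\Xi_s$, and label each vertex of $\cC_s$ by the first $x$ for which it lies in $\cC^{h^x}$. The labels are monotone along branches, so they give a short partition. On each part there is a minimizer $h$ with $\sum\sigma_v\le C$ along every branch. Cut again whenever the partial sums of $\sigma$ pass a multiple of $\delta$, making each vertex where this happens a piece by itself. By (a), we may now assume that our system has a minimizer $h$ with $\sum\sigma_v\le\delta$ along every branch.

Normalize $h$ and choose a coordinate $i$ so that $|h_o^i|=|h_o|=1$. Let $\mu_v=\lambda_i^{\dist(o,v)}$. For $y\in\R^D$, let $y^<$ and $y^=$ consist of the coordinates $y^j$ with $\lambda_j<\lambda_i$ and $\lambda_j=\lambda_i$, respectively. For every $Y$ and $v\neq o$, triangularity gives
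\begin{equation}\label{slow}
\frac{|Y_v^<|}{\mu_v}\le\frac34\frac{|Y_{\hat v}^<|}{\mu_{\hat v}}+\frac{|\partial Y_v|}{\mu_v},\qquad\Bigl|\frac{Y_v^=}{\mu_v}-\frac{Y_{\hat v}^=}{\mu_{\hat v}}\Bigr|\le\delta\frac{|Y_{\hat v}^<|}{\mu_{\hat v}}+\frac{|\partial Y_v|}{\mu_v}.
\end{equation}

Follow a branch up to and including the first vertex, if any, where $|h_v|>2\mu_v$. On this stretch $|\partial h_v|\le C(m)\sigma_v\mu_v$. For small $\delta$, \eqref{slow} shows that
$$|h_v^<|\le\tfrac32\mu_v,\qquad\sum_v|h_v^<|/\mu_v\le6,\qquad|h_v^=/\mu_v-h_o^=|\le\tfrac12.$$
So where $|h_v|$ first exceeds $2\mu_v$, the largest coordinate $j$ of $h_v$ has $\lambda_j>\lambda_i$. We start a new piece at that vertex and repeat the construction. A branch meets at most $m+1$ of these pieces. By (a), we may therefore assume that
\begin{equation}\label{pivot}
\tfrac12\mu_v\le|h_v^i|\le|h_v|\le2\mu_v\ \text{ for all }v,\qquad\sum|h_v^<|/\mu_v\le6\ \text{ along every branch}.
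\end{equation}

\medskip\noindent\emph{Step 5: Removing one coordinate.}
Let $\pi_vy=y-(y^i/h_v^i)h_v$. This is a projection of norm at most $5$ onto the hyperplane $H=\{y^i=0\}$. Consider the reduced system on $H$, with the same $w_v$ and $B_v$, and with
$$A'_vy=\pi_vA_vy=A_vy-\frac{(U_vy)^i}{h_v^i}h_v\qquad(y\in H).$$
Write $\partial'$ for its difference operator. The number $(U_vy)^i$ depends only on $y^<$. So the rows $j$ of the last term with $\lambda_j\ge\lambda_i$ have the form allowed for $U_v$. The other rows are summable along branches, by \eqref{pivot}. The reduced system is thus $C$-triangular, and by the induction hypothesis it is $C$-solvable.

We compare the two systems for the same data $f$ and initial state $0$. Note that $|h_v^-|\le4\mu_v$. We use the convention $\kappa_{\hat o}=0$.

Given $Y$, let $\kappa_v=Y_v^i/h_v^i$ and $Y'=Y-\kappa h$. Then $Y'$ takes values in $H$, and
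$$\partial'Y'_v=\pi_v(\partial Y_v-\kappa_{\hat v}\partial h_v).$$
By \eqref{slow} and \eqref{pivot}, $|\kappa_v|\le C\sum_{u\le v}|\partial Y_u|/\mu_u$. Hence \eqref{hardy} gives
$$\sum_v\nu_v\bigl(|\kappa_v|^p+|\kappa_{\hat v}|^p\bigr)\le C\sum_vw_v|\partial Y_v|^p.$$
So the reduced energy of $Y'$ is at most $C$ times the energy of $Y$.

Conversely, given $Y'$ with values in $H$, define
$$\kappa_o=0,\qquad\kappa_v=\kappa_{\hat v}+(U_vY'_{\hat v})^i/h_v^i,\qquad Y=Y'+\kappa h.$$
Then $Y$ depends linearly on $Y'$, and $\partial Y_v=\partial'Y'_v+\kappa_{\hat v}\partial h_v$. For $y\in H$ we have $|(A'_vy)^<|\le(\frac12\lambda_i+5\delta)|y^<|$. So the first inequality in \eqref{slow} holds for $Y'$ and $\partial'$, and therefore $|\kappa_v|\le C\sum_{u\le v}|\partial'Y'_u|/\mu_u$. By \eqref{hardy} again, the energy of $Y$ is at most $C$ times the reduced energy of $Y'$.

Composing the linear solution of the reduced system with the map $Y'\mapsto Y$, we see that the original system is $C$-solvable. This finishes the induction, and with it the proofs of Lemmas \ref{tree}, \ref{square} and \ref{fixed}. \hfill$\qed$

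\begin{thebibliography}{99}

\bibitem{AH} D. R. Adams and L. I. Hedberg, \emph{Function Spaces and Potential Theory}, Springer, 1996.

\bibitem{CFI} J. Carruth, A. Frei-Pearson and A. Israel, \emph{The norm of linear extension operators for $C^{m-1,1}(\R^n)$}, arXiv:2109.03770.

\bibitem{CI} J. Carruth and A. Israel, \emph{The Sobolev extension problem on trees and in the plane}, preprint, 2024.

\bibitem{Ch} A. Chang, \emph{The Whitney extension theorem in high dimensions}, arXiv:1508.01779.

\bibitem{FIL1} C. Fefferman, A. Israel and G. K. Luli, \emph{Sobolev extension by linear operators}, J. Amer. Math. Soc. 27 (2014), 69--145.

\bibitem{FIL2} C. Fefferman, A. Israel and G. K. Luli, \emph{The structure of Sobolev extension operators}, arXiv:1206.1979.

\bibitem{FK} C. Fefferman and B. Klartag, \emph{Linear extension operators for Sobolev spaces on radially symmetric binary trees}, Adv. Nonlinear Stud. 23 (2023).

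\bibitem{Ga} A. M. Garsia, \emph{Martingale Inequalities: Seminar Notes on Recent Progress}, Benjamin, 1973.

\bibitem{Is} A. Israel, \emph{A bounded linear extension operator for $L^{2,p}(\R^2)$}, Ann. of Math. 178 (2013), 183--230.

\bibitem{JL} F. Jiang and G. K. Luli, \emph{Bounded linear Sobolev extension operators on weighted trees via martingales and complemented subspaces of $\ell_p$}, arXiv:2612.23729.

\bibitem{Ke} A. S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{Le} D. R. Lewis, \emph{Finite dimensional subspaces of $L_p$}, Studia Math. 63 (1978), 207--212.

\bibitem{Sh} P. Shvartsman, \emph{Sobolev $W^1_p$-spaces on closed subsets of $\R^n$}, arXiv:0806.2430.

\bibitem{So} A. Sobczyk, \emph{Projections in Minkowski and Banach spaces}, Duke Math. J. 8 (1941), 78--106.

\bibitem{St1} E. M. Stein, \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}, Princeton University Press, 1970.

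\bibitem{St2} E. M. Stein, \emph{Some results in harmonic analysis in $\R^n$, for $n\to\infty$}, Bull. Amer. Math. Soc. 9 (1983), 71--73.

\bibitem{Tr} H. Triebel, \emph{Theory of Function Spaces}, Birkh\"auser, 1983.

\bibitem{Ty} A. Tyulenev, \emph{Almost sharp descriptions of traces of Sobolev $W_p^1(\R^n)$-spaces to arbitrary compact subsets of $\R^n$. The case $p\in(1,n]$}, arXiv:2109.07553.

\bibitem{YYZ} D. Yang, W. Yuan and Y. Zhao, \emph{Planar Sobolev extension and trace}, arXiv:2612.16956.

\end{thebibliography}

\end{document}
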